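\documentclass[11pt,leqno]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Af}{{\mathbb A}_f}
\newcommand{\X}{{\mathfrak X}}
\newcommand{\LL}{{\mathcal L}}
\newcommand{\PP}{{\mathcal P}}
\newcommand{\NN}{{\mathcal N}}
\newcommand{\KK}{{\mathcal K}}
\newcommand{\HH}{{\mathcal H}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\Fl}{\operatorname{Fl}}
\newcommand{\Pos}{\operatorname{Pos}}
\newcommand{\Neg}{\operatorname{Neg}}
\newcommand{\Lor}{\operatorname{Lor}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Gal}{\operatorname{Gal}}
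\newcommand{\Ker}{\operatorname{Ker}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\hocolim}{\operatorname*{hocolim}}

\title{Weights and formality beyond the projective locus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\tableofcontents

\section*{Introduction}

There are two well-tried ways to show that a DG algebra of geometric
origin is formal. The first uses {\em weights} \cite{DGMS,Su,CH}, and it
needs an algebraic variety or a compact K\"ahler manifold to start
with. The second uses {\em twistor families}: Kaledin \cite{K} collects
the obstructions into one class that varies well in families (see also
\cite{L,E}), and Kaledin and Lehn \cite{KL} kill this class by spreading
it over a twistor line. The second method seems to take us out of reach of
the first. A very general member of a twistor family is not
algebraic. Neither is the moduli space swept out by the twistor lines, nor
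its period space, which is an arithmetic quotient attached to the
non-Hermitian group $SO(3,q)$ (compare \cite{GRT}).

We show that in a large range of degrees, these spaces have weights after
all. The projective members of a complete family of hyperk\"ahler
manifolds form a countable dense union of hypersurfaces. Glue these
hypersurfaces abstractly along their intersections. It turns out that the
result has the same cohomology as the whole base in all degrees less than
$b_2-3$. Consequently, in these degrees {\em the cohomology of the moduli
space of unpolarized hyperk\"ahler manifolds carries a Galois action and a
mixed Hodge structure} (Theorem~\ref{hk}). For K3 surfaces, this covers
the degrees up to $18$. A similar statement holds for the twistor spaces
of the arithmetic manifolds defined by quadratic forms of any signature
$(p,q)$, $p \geq 3$, with Shimura varieties in place of the projective
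locus (Theorem~\ref{shimura}).

We then use the weights to extend the theorem of Deligne, Griffiths,
Morgan and Sullivan to non-Hermitian locally symmetric spaces: {\em for
every even $p$, the compact arithmetic manifolds defined by quadratic
forms of signature $(p,q)$ are $(q-2)$-formal} (Theorem~\ref{formal}). The
Hodge structure on $H^i$ is not pure of weight $i$, so that it does not
give formality by itself. However, a positive $p$-plane splits into $p/2$
two-planes, each of them contributes its own system of weights, and these
weights add up to the degree.

Density of the projective locus is classical \cite{H}, and chains of
projective families, which amount to the degree $0$ case of our statement,
have been used in the study of motives \cite{So}. The moduli space of
Ricci-flat metrics on a K3 surface has been studied by topological methods
\cite{GKT}, and the low-degree cohomology of orthogonal groups by
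automorphic ones \cite{BMM}. We know of no earlier construction of a
Galois action or a mixed Hodge structure on either. Our results have two
limitations. They say nothing in degrees above $q$, and for odd $p$, we
prove formality only for a frame bundle over the manifold and not for the
manifold itself.

\subsection*{Acknowledgements.} Several ideas are borrowed. Playing a
discrete set of vertices against a continuous one is familiar from
\cite{GRW}, and highly connected posets of subspaces in a quadratic space
appear in \cite{V}. Special points are used to control a Galois action on
the homology of arithmetic groups in \cite{FGV}. The special shape of the
harmonic forms in Lemma~\ref{vz} is central to \cite{BMM}, and
Lemma~\ref{sullivan} is a truncated form of a criterion of Sullivan.

\section{The rational locus.}

Say that a continuous map $f:A \to B$ is {\em $n$-acyclic} if
$H_i(B,A;\LL)=0$ for all $i \leq n$ and all local systems $\LL$ on
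$B$. Such a map is bijective on cohomology in degrees $<n$ and injective
in degree $n$. We denote by $|A_\bullet|$ the realization of a
semi-simplicial space. We will use three standard facts.
\begin{enumerate}
\item[(a)] A map is $n$-acyclic if and only if its homotopy fibers have no
reduced homology in degrees $<n$. Hence the property is preserved by
homotopy base change and by homotopy quotients, and it can be checked
after base change along a surjective fibration.
\item[(b)] If $f$ is $n$-acyclic, then $g \circ f$ is $n$-acyclic if and
only if $g$ is.
\item[(c)] If a map of semi-simplicial spaces is $(n-j)$-acyclic on
$j$-simplices for every $j$, then its realization is $n$-acyclic.
\end{enumerate}

For an augmented semi-simplicial manifold $E_\bullet \to E_{-1}$ and a
local system on $E_{-1}$, let $C(E)=\bigoplus_{j \geq -1}C_*(E_j)[j+1]$ be
the total complex of singular chains. It computes the homology of the pair
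$(E_{-1},|E_\bullet|)$.

\begin{lemma}\label{fibers}
Assume given an augmented semi-simplicial manifold $E$ over a manifold
$B$, and assume that all the maps $E_j \to B$ are submersions. If
$H_i(C(E_b))=0$ for all $i<n$ and all fibers $E_b$, then $H_i(C(E))=0$ for
$i<n$. Moreover, for any dense subset $B_0 \subset B$, the group
$H_n(C(E))$ is generated by the images of the groups $H_n(C(E_b))$,
$b \in B_0$.
\end{lemma}

\begin{proof}
For a submersion $f:M \to B$ and a local system $\LL$ on $M$, consider the
complex $Rf_!(\LL \otimes \omega_{M/B})$, where $\omega$ denotes the
dualizing complex. By base change and Poincar\'e duality
\cite[Chapters II, III]{KS}, its stalk at $b$ is the chain complex of the
fiber $M_b$, and applying $R\Gamma_c(B,-\otimes\omega_B)$ to it gives the
chain complex of $M$. It is covariant in $M$. (For a strictly functorial
model, sheafify the chains formed by families of simplices
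$U \times \Delta^r \to M$ over open sets $U \subset B$.) Totalizing, we
obtain a complex of sheaves $\KK$ on $B$ with
$$
\KK_b \cong C(E_b), \qquad R\Gamma_c(B,\KK \otimes \omega_B) \cong C(E).
$$
The map $C(E_b) \to C(E)$ is induced by the canonical map
$\Z_b \to \omega_B$ from the skyscraper sheaf.

By assumption, $\KK$ has no homology sheaves in degrees $<n$. Since
$\Gamma_c(B,-)$ has cohomological dimension $d=\dim B$, the same vanishing
holds for $C(E)$, and $H_n(C(E))=H^d_c(B,\HH_n(\KK)\otimes
\mathrm{or}_B)$. The functor $H^d_c$ is right-exact, and $\HH_n(\KK)$ is a
quotient of a sum of sheaves $\Z_U$, where $U$ runs over open
balls. Finally, $H^d_c(U,\mathrm{or}_U)$ is generated by the class of any
point of $U$, and we can take this point in $B_0$.
\end{proof}

Now fix a finite-dimensional real vector space $V$ and a countable dense
subset $V_0 \subset V$, whose elements we call {\em rational}. Assume
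given a manifold $T$ and a submersion $t \mapsto H_t$ from $T$ to the
Grassmannian of $N$-dimensional subspaces in $V$. Assume also given
non-empty convex subsets $K_t \subset H_t$ whose union $K$ is open in the
total space of the bundle $H$. For a linearly independent sequence
$\rho=(v_1,\dots,v_r)$ in $V$, set
$$
T_\rho=\{t \in T \mid v_1,\dots,v_r \in K_t\}.
$$
The manifold of pairs $(t,\rho)$ with $t \in T_\rho$ maps submersively to
$V^r$. Indeed, it is open in the pullback of the bundle of $r$-frames over
the Grassmannian, and this bundle maps $GL(V)$-equivariantly onto an open
orbit in $V^r$. In particular, $T_\rho$ is a manifold.

\begin{defn}
The {\em rational locus} $T_\bullet$ is the semi-simplicial manifold
$T_j=\coprod_\sigma T_\sigma$, where $\sigma$ runs over linearly
independent sequences of $j+1$ rational vectors. The face maps forget a
vector.
\end{defn}

\begin{theorem}\label{main}
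The map $|T_\bullet| \to T$ is $(N-1)$-acyclic.
\end{theorem}

\begin{proof}
Fix a local system on $T$. For an independent sequence $\rho$ of $r$
vectors, not necessarily rational, consider the total complex
$$
C(\rho)=\bigoplus_\sigma C_*(T_{\rho\sigma})[\,|\sigma|\,].
$$
Here $\sigma$ runs over sequences of rational vectors, the empty one
included, such that the concatenation $\rho\sigma$ is independent, and
$|\sigma|$ is the length. We will prove that
\begin{equation}\label{claim}
H_i(C(\rho))=0 \qquad\text{for } i<N-r.
\end{equation}
The Theorem is the case $r=0$. For $r=N$ there is nothing to prove, and we
use descending induction on $r$. Set
$$
E_\sigma=\{(t,e) \mid t \in T_{\rho\sigma},\ e \in K_t,\
e \notin \operatorname{span}(\rho\sigma)\}.
$$
These form an augmented semi-simplicial manifold $E$, with two
projections.

First, forget $e$. By convexity, the projection $K|_{T_{\rho\sigma}} \to
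T_{\rho\sigma}$ is a homotopy equivalence. The manifold $E_\sigma$ is
obtained from $K|_{T_{\rho\sigma}}$ by removing a closed submanifold of
codimension $N-r-|\sigma|$. Thus the map $E_\sigma \to T_{\rho\sigma}$ has
no relative homology below this degree. Taking account of the shifts, we
see that
$$
H_i(C(E)) \to H_i(C(\rho))
$$
is surjective for $i<N-r$.

Next, forget $t$. The map $E_\sigma \to V$ is a submersion, and the fiber
of $E$ over a vector $e$ has total complex $C(\rho e)$ (it is empty if
$e \in \operatorname{span}(\rho)$). By induction and Lemma~\ref{fibers},
$H_i(C(E))$ vanishes for $i<N-r-1$, while for $i=N-r-1$, it is generated
by the images of $H_i(C(\rho e))$ with {\em rational} $e$. But for a
rational $e$, the map $C(\rho e) \to C(\rho)$ is homotopic to $0$: the
homotopy sends the summand $C_*(T_{\rho e\sigma})$ indexed by $\sigma$
identically to the summand indexed by $e\sigma$. This proves
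\eqref{claim}.
\end{proof}

\section{Hyperk\"ahler manifolds.}

By a hyperk\"ahler manifold we understand a simply connected compact
complex manifold $X$ of K\"ahler type such that $H^0(X,\Omega^2_X)$ is
spanned by a symplectic form. Fix a deformation class, and let $\X$ be the
analytic stack of all manifolds in this class, with universal family
$f$. The Kuranishi spaces are smooth, and they form an \'etale atlas of
$\X$. K\"ahler cones being convex, $\X$ has the homotopy type of the space
of pairs of a manifold and a K\"ahler class; this is the bundle of twistor
spheres over the moduli orbifold of hyperk\"ahler metrics.

Let $\X_j$ be the stack of tuples $(X,h_0,\dots,h_j)$, where $X$ is in
$\X$ and the $h_i \in H^2(X,\Q)$ are linearly independent K\"ahler
classes, that is, classes of ample $\Q$-divisors. We obtain a
semi-simplicial stack with an augmentation $\varepsilon:\X_\bullet \to
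\X$.

We need a remark on infinite unions. Let $S_\bullet$ be a semi-simplicial
scheme or Deligne--Mumford stack over a number field $F \subset \C$ whose
terms are countable disjoint unions of components of finite type. Then
$S_\bullet$ is an increasing union of semi-simplicial subobjects with
finitely many components in total. Its cohomology with finite or rational
coefficients is the inverse limit of theirs, since the Mittag-Leffler
condition is automatic. Therefore $H^i(S_\bullet(\C),\Z/m)$ is a profinite
$\Gal(\overline{F}/F)$-module, by comparison with \'etale cohomology, and
$H^i(S_\bullet(\C),\Q)$ is an inverse limit of mixed Hodge structures, by
\cite{D1}. If the latter space has finite dimension, it coincides with the
stable image in one of the terms of the limit, so that it is a mixed Hodge
structure in the usual sense.

\begin{theorem}\label{hk}
Let $q=b_2(X)-3$, and assume that $q \geq 1$.
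\begin{enumerate}
\item[(i)] For any local system $\LL$ on $\X$, the map
$H^i(\X,\LL) \to H^i(\X_\bullet,\varepsilon^*\LL)$ is bijective for $i<q$
and injective for $i=q$.
\item[(ii)] The stack $\X_\bullet$ is algebraic, and it is defined over a
totally real number field $F$.
\item[(iii)] For $i<q$, the groups $H^i(\X,R^lf_*\Z/m)$ carry a natural
action of $\Gal(\overline{F}/F)$, and $H^i(\X,\Q)$ is naturally an inverse
limit of mixed Hodge structures. Both structures are compatible with
products.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $T$ be a small ball in a Kuranishi space. Take $V=H^2(X,\R)$,
$V_0=H^2(X,\Q)$, $H_t=H^{1,1}(X_t,\R)$, and let $K_t$ be the K\"ahler
cone. The subspace $H_t$ is the orthogonal to the period plane. By the
local Torelli theorem \cite{B}, $t \mapsto H_t$ is a local diffeomorphism
to the Grassmannian of subspaces of dimension $N=q+1$. The set $K$ is open
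by the stability of K\"ahler metrics under small deformations. The base
change of $\X_\bullet$ to $T$ is the rational locus $T_\bullet$. By
Theorem~\ref{main}, the cone of the map $\LL \to
R\varepsilon_*\varepsilon^*\LL$ has no cohomology sheaves in degrees $<q$,
which proves (i).

Let $\X'_\bullet$ be the union of the stacks $\X_\bullet$ over all
deformation classes with the given dimension and $b_2$. The Hilbert scheme
construction presents $\X'_j$ as a countable disjoint union of
Deligne--Mumford stacks of finite type (see \cite{A} for $j=0$; the other
classes $h_i$ are points of the relative Picard scheme, up to
denominators). Being hyperk\"ahler is invariant under $\Aut(\C)$, so that
$\X'_\bullet$ is defined over $\Q$. By (i) with $i=0$, the connected
components of $|\X'_\bullet|$ are exactly the deformation classes. The
Galois group of $\Q$ permutes them. The stabilizer of a class is open,
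since it contains the stabilizer of a geometric component of $\X_0$; let
$F$ be its fixed field. Complex conjugation fixes {\em every} class,
because $X$ and $\overline{X}$ are antipodal members of a twistor
family. Hence $F$ is totally real, and we have (ii). Finally, (iii)
follows from (i), (ii) and the preceding remark, which applies equally to
the \'etale sheaves $R^lf_*\Z/m$.
\end{proof}

\begin{remark}
For $b_2 \geq 5$, every class in $H_2(\X,\Q)$ comes from
$\X_\bullet$. Thus a twistor sphere, on which the Hodge line bundle has
degree $-2$, is homologous to a cycle assembled from projective
families, although this line bundle is ample on each polarized moduli
space.
\end{remark}

\section{Orthogonal groups.}\label{orth}

Let $F \subset \R$ be a totally real number field, and let $V$ be a
non-degenerate quadratic space over $F$. Signatures will refer to $V_\R=V
\otimes_F \R$; let $(p,q)$ be the signature of $V$. We apply
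Theorem~\ref{main} to the dense subset $V \subset V_\R$. Letters $L$, $E$
will denote $F$-subspaces of $V$.

Denote by $\Gr_a(V)$ the space of positive definite $a$-planes in $V_\R$,
and by $\Pos(V)$ the space of positive vectors. Note that $\Gr_p(V)$ is a
symmetric space, hence contractible. Let $\Neg(V)$ be the semi-simplicial
set of independent sequences in $V$ with negative definite span. Let
$\Lor(V)$ be that of independent sequences $(h_0,\dots,h_j)$ which span a
subspace of signature $(1,j)$ and lie in one half of its positive cone.

\begin{lemma}\label{frames}
The map $|\Neg(V)| \to \mathrm{pt}$ is $(q-1)$-acyclic. If $p \geq 1$, the
map $|\Lor(V)| \to \Pos(V)$ which is linear on simplices is $q$-acyclic.
\end{lemma}

\begin{proof}
For the first claim, take $T=\Gr_p(V)$ and $K_W=H_W=W^\perp$, so that
$N=q$. Then $T_\sigma=\Gr_p(\sigma^\perp)$ is contractible for $\sigma$ in
$\Neg(V)$ and empty otherwise.

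For the second claim, let $T$ consist of planes $P \in \Gr_{p-1}(V)$
together with a half $K_P$ of the positive cone in $H_P=P^\perp$, so that
$N=q+1$. Then $T_\sigma$ is contractible for $\sigma$ in $\Lor(V)$ and
empty otherwise. Both projections $T \leftarrow K \to \Pos(V)$ are
homotopy equivalences, and convex combinations of the $h_i$ lift the map
$|T_\bullet| \to T$ to $K$.
\end{proof}

We now pass from sequences to subspaces. Let $\PP$ be a set of subspaces
in $V$ ordered by inclusion, and let $\Phi \to \Phi'$ be a map of
covariant functors from $\PP$ to spaces. Filter the homotopy colimit of
$\Phi$ by the dimension of the smallest member of a chain. The successive
quotients are wedges of the spaces $\Phi(L)_+ \wedge (|\PP_{\geq
L}|/|\PP_{>L}|)$, and $|\PP_{\geq L}|$ is a cone. By the K\"unneth
formula, we obtain one more fact.
\begin{enumerate}
\item[(d)] Assume that for every $L$ there are $d$, $e$ with $d+e>n$ such
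that $\Phi(L) \to \Phi'(L)$ is $(d-1)$-acyclic and $|\PP_{>L}| \to
\mathrm{pt}$ is $(e-1)$-acyclic. Then $\hocolim\Phi \to \hocolim\Phi'$ is
$n$-acyclic.
\end{enumerate}

\begin{lemma}\label{neg}
Let $\NN(V)$ be the poset of non-zero negative definite subspaces in
$V$. Then $|\NN(V)| \to \mathrm{pt}$ is $(q-1)$-acyclic.
\end{lemma}

\begin{proof}
We use induction on $q$; for $q=0$ the claim is empty. We have
$\NN(V)_{>E} \cong \NN(E^\perp)$. Apply (d) to the map $\Phi(E)=|\Neg(E)|
\to \mathrm{pt}$, with $d=\dim E$ and $e=q-\dim E$. Since every sequence
lies in a smallest $E$, we have $\hocolim\Phi \simeq |\Neg(V)|$. Thus
$|\Neg(V)| \to |\NN(V)|$ is $(q-1)$-acyclic, and we conclude by (b) and
Lemma~\ref{frames}.
\end{proof}

\begin{lemma}\label{poset}
For $0 \leq a \leq p$, let $\PP_a(V)$ be the poset of non-degenerate
subspaces $L \subset V$ of signature $(a,j)$, $0 \leq j \leq q$. Then the
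map
$$
\hocolim_{L \in \PP_a(V)}\Gr_a(L) \to \Gr_a(V)
$$
is $q$-acyclic.
\end{lemma}

\begin{proof}
For $a=0$, the poset has a least element, and both sides are
contractible. We use induction on $a$. For $L=V$ or $L \in \PP_a(V)$, let
$\Fl(L)$ be the space of pairs of a plane $N \in \Gr_a(L)$ and a non-zero
vector $v \in N$. By (a), it suffices to prove that $\hocolim\Fl(L) \to
\Fl(V)$ is $q$-acyclic.

The space $\Fl(L)$ is a bundle over $\Pos(L)$ with fibers
$\Gr_{a-1}(v^\perp \cap L_\R)$. Let $\Fl'(L)$ be the realization of the
semi-simplicial space
$$
\coprod_{\sigma \in \Lor(L)}\Gr_{a-1}(\sigma^\perp \cap L).
$$
It maps to $\Fl(L)$: a point of the simplex $\sigma$ gives a positive
vector $v$, and we add $v$ to the given $(a-1)$-plane. The inclusion
$\Gr_{a-1}(\sigma^\perp \cap L) \subset \Gr_{a-1}(v^\perp \cap L_\R)$ is a
homotopy equivalence, since the two ambient spaces differ by a negative
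definite summand. Thus $\Fl'(L) \to \Fl(L)$ is a homotopy base change of
$|\Lor(L)| \to \Pos(L)$. By Lemma~\ref{frames}, it is $j$-acyclic, where
$j$ is the negative index of $L$. Consider the commutative square
$$
\begin{array}{ccc}
\hocolim\Fl'(L) & \longrightarrow & \Fl'(V)\\
\downarrow & & \downarrow\\
\hocolim\Fl(L) & \longrightarrow & \Fl(V).
\end{array}
$$
We have just seen that the right-hand map is $q$-acyclic. So is the
left-hand one: we have $\PP_a(V)_{>L} \cong \NN(L^\perp)$, and (d) applies
with $d=j+1$, $e=q-j$. Over an $i$-simplex $\sigma$ of $\Lor(V)$, the top
map is
$$
\hocolim_{L' \in \PP_{a-1}(\sigma^\perp)}\Gr_{a-1}(L') \to
\Gr_{a-1}(\sigma^\perp).
$$
The signature of $\sigma^\perp$ is $(p-1,q-i)$, so that this map is
$(q-i)$-acyclic by induction. By (c), the top map is $q$-acyclic, and by
(b), so is the bottom one.
\end{proof}

From now on, assume that $p \geq 3$, $q \geq 2$, and that $V$ is definite
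at all the other real places of $F$. Set $a=p-2$. The {\em twistor space}
$Z$ is the space of pairs $(N,P)$ of a plane $N \in \Gr_a(V)$ and an
oriented positive $2$-plane $P \perp N$. The map $(N,P) \mapsto N \oplus P$
is a bundle over the symmetric space $\Gr_p(V)$. Its fibers are smooth
complex quadrics; for $p=3$, they are the twistor spheres. The map $(N,P)
\mapsto P$ is a homotopy equivalence between $Z$ and the period domain of
Hodge structures of K3 type on $V_\R$.

For $L \in \PP_a(V)$ of signature $(a,j)$, let $D(L)$ be the space of
oriented positive $2$-planes in $L^\perp_\R$. Since $L^\perp$ has
signature $(2,q-j)$, this is a union of two {\em Hermitian} symmetric
domains. For a chain $c=(L_0 \subset \dots \subset L_r)$ in $\PP_a(V)$,
set $Z_c=\Gr_a(L_0) \times D(L_r) \subset Z$. These spaces form a
semi-simplicial manifold $Z_\bullet$. The fiber of $Z$ over a plane $N \in
\Gr_a(L_0)$ has two contractible components, and it is homotopy equivalent
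to its subset $D(L_r)$. Hence by (a) and Lemma~\ref{poset},
\begin{equation}\label{model}
\text{the map $|Z_\bullet| \to Z$ is $q$-acyclic.}
\end{equation}
Let $\mathbf{G}=\operatorname{Res}_{F/\Q}SO(V)$, and for a neat compact
open subgroup $U \subset \mathbf{G}(\Af)$, set
$$
Z_U=\mathbf{G}(\Q)\backslash(Z \times \mathbf{G}(\Af)/U).
$$
This is a finite union of quotients of $Z$ by congruence subgroups.

\begin{theorem}\label{shimura}
For $i<q$, the space $H^i(Z_U,\Q)$ carries a natural mixed Hodge
structure. For $i<q-1$, the group $H^i(Z_U,\Z/m)$ carries a natural
continuous action of $\Gal(\overline{F}/F)$. These structures are
compatible with products, with Hecke operators, and with restriction to
the Shimura varieties of positive dimension defined by the domains $D(L)$.
\end{theorem}

\begin{proof}
Let $\mathcal{Q}$ be a skeleton of the category of abstract quadratic
spaces isometric to a member of $\PP_a(V)$, with isometric embeddings as
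morphisms. Define a contravariant functor on $\mathcal{Q}$ by
$$
S(L)=\mathbf{G}(\Q)\backslash\Big(\coprod_{\iota:L \to V}D(\iota L)
\times \mathbf{G}(\Af)/U\Big).
$$
The category of pairs $(L,\iota)$ is equivalent to $\PP_a(V)$, the spaces
$\Gr_a(L_0)$ are contractible, and the actions of $\mathbf{G}(\Q)$ are
free since $U$ is neat. Therefore taking homotopy quotients in
\eqref{model} gives a $q$-acyclic map
$$
\hocolim_{\mathcal{Q}^{op}}S(L) \to Z_U
$$
in the homotopy category.

By Witt's theorem, $\mathbf{G}(\Q)$ acts transitively on the embeddings
$\iota$, with stabilizer $SO(L^\perp)$. Thus $S(L)$ is a countable
disjoint union of Shimura varieties for $SO(L^\perp)$. The maps between
the $S(L)$ are induced by morphisms of Shimura data and by Hecke
translations, so that they are algebraic. Hence the homotopy colimit is
the realization of a semi-simplicial scheme, with terms $\coprod_{L_0 \to
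\dots \to L_r}S(L_r)$. Since $H^i(Z_U,\Q)$ is finite-dimensional, the
remark before Theorem~\ref{hk} gives the mixed Hodge structure.

Now discard the spaces $L$ of signature $(a,q)$. They are the maximal
elements of $\PP_a(V)$, and for such an $L$, the poset $\PP_a(V)_{<L}$ is
opposite to $\NN(L)$. By Lemma~\ref{neg}, what remains of the homotopy
colimit still maps to $Z_U$ by a $(q-1)$-acyclic map. All the remaining
Shimura data have signature $(2,r)$ with $r \geq 1$, hence reflex field
$F$. By the existence and functoriality of canonical models \cite{D2}, the
remaining semi-simplicial scheme is defined over $F$. This gives the
Galois action. Changes of level and Hecke translations act on the whole
diagram by finite \'etale maps defined over $F$, and the compatibilities
follow.
\end{proof}

\section{Formality.}

Recall that a commutative DG algebra is {\em $n$-formal} if it is
connected to its cohomology algebra by a chain of DG algebra maps which
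are bijective on cohomology in degrees $\leq n$ and injective in degree
$n+1$. A space is $n$-formal if its rational de Rham algebra is. An {\em
$n$-minimal model} of $A$ is a map $M \to A$ of the same kind from a
minimal algebra generated in degrees $\leq n$. In \cite{K}, formality is
the triviality of the deformation of $A$ to its cohomology. We will
trivialize this deformation by lifting a grading automorphism, as in
\cite[\S 12]{Su}.

\begin{lemma}\label{sullivan}
Let $A$ be a commutative DG algebra over $\Q$ with finite-dimensional
cohomology, $H^0(A)=\Q$ and $H^1(A)=0$, and let a finite group $\Sigma$
act on $A$. Let $M$ be an $n$-minimal model of $A$. Assume that for some
real $t>1$, an automorphism of $M \otimes \R$ acts on $H^i$ by $t^i$ for
all $i \leq n$. Then $A^\Sigma$ is $(n-1)$-formal.
\end{lemma}

\begin{proof}
Choose $M \to A$ equivariant. The group $\Aut(M)$ is algebraic over $\Q$,
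and by induction on the degrees of generators, the kernel $R$ of its
action on $H^{\leq n}$ is unipotent. The image of this action is Zariski
closed, so that it contains the whole grading torus. The automorphisms
which act on $H^i$ by $2^i$ therefore form an $R$-torsor. It has a
rational point, and since $\Sigma$ is finite and $R$ is unipotent, it has
a rational point $\varphi$ commuting with $\Sigma$.

Grade $M$ by generalized eigenspaces of $\varphi$, and say that the
eigenvalue $2^w$ has weight $w$. We claim that $M^i$ has weights $\geq
i$. Indeed, closed generators of degree $i$ have weight $i$, and modulo
these, the differential embeds generators of degree $i$ into decomposable
elements of degree $i+1$, modulo the differentials of decomposables. The
claim follows by induction. It implies that every element of $M^i$ of
weight $i$ is closed. Send such an element to its class in $H^i(A)$, and
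send elements of higher weight to $0$. We obtain an equivariant DG algebra
map $M \to H^*(A)$ which is bijective on $H^{\leq n}$. It remains to take
$\Sigma$-invariants.
\end{proof}

Keep the setting of Section~\ref{orth}, and assume that $F \neq \Q$ and $q
\geq 3$. Let $G=SO_0(p,q)$ be the identity component of $SO(V_\R)$, and
let $\Gamma \subset G$ be a torsion-free arithmetic subgroup of
$SO(V)$. Since $V$ is anisotropic,
$$
Y=\Gamma\backslash\Gr_p(V)
$$
is a compact manifold. Its tangent space at a plane $W$ is
$\Hom(W,W^\perp)$. Let $\Psi_k$ be the space of harmonic $pk$-forms on $Y$
whose value at every point $W$ transforms under $GL(W)$ by the character
$\det^k$.

\begin{lemma}\label{vz}
Multiplication by characteristic classes of the tautological bundle $W$
gives an isomorphism
$$
\bigoplus_{k \geq 0}\Psi_k \otimes H^*(BSO(p),\R) \to H^*(Y,\R)
$$
in all degrees less than $q$.
\end{lemma}

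\begin{proof}
By Matsushima's formula and the classification of Vogan and Zuckerman
\cite{VZ}, $H^*(Y,\C)$ is a sum of relative Lie algebra cohomology groups
of the modules $A_{\mathfrak q}$. Such a module is determined by a real
point of a compact Cartan subalgebra. This point acts on $\C^p$ and $\C^q$
with real eigenvalues $\xi$ and $\eta$, both collections being symmetric
about $0$. Let $\mathfrak l$ be its centralizer, and let ${\mathfrak
p}^+ \subset {\mathfrak p}=\C^p \otimes \C^q$ be the sum of the
eigenspaces with $\xi+\eta>0$, of dimension $R$. The cohomology of
$A_{\mathfrak q}$ is the cohomology of the compact symmetric space of
$\mathfrak l$ shifted by $R$, and invariant forms act on it by
restriction. In degree $R$, the harmonic forms are supported on the
irreducible $SO(p) \times SO(q)$-module generated by $\Lambda^R{\mathfrak
p}^+ \subset \Lambda^R{\mathfrak p}$.

Assume that the largest eigenvalue $\xi=x$ is positive, and let $s$ be the
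multiplicity of $x$ among the $\eta$. The two eigenvalues $\xi=\pm x$
together contribute $q-s$ to $R$. Since $p \geq 3$, there is a further
eigenvalue $\xi \geq 0$, and it contributes at least $s$. Thus $R \geq q$.

In degrees $<q$, we may therefore assume that all $\xi$ vanish. Then
${\mathfrak p}^+=\C^p \otimes \C^k$ for some $k$, we have $R=pk$, and the
harmonic forms of degree $R$ lie in $\Psi_k$. The compact symmetric space
of $\mathfrak l$ is the Grassmannian of oriented $p$-planes in
$\R^{p+q-2k}$. Its cohomology coincides with that of $BSO(p)$ in degrees
$<q-2k$, which suffices since $pk \geq 2k$.

Finally, $\Psi_k$ contains nothing else. By Cauchy's formula, the
$\det^k$-isotypic part of $\Lambda^{pk}{\mathfrak p}$ is the $GL(q)$-module
with rectangular diagram $(p^k)$. A harmonic form in it which comes from a
module with $k'<k$ would be a sum of products of elements of $\Psi_{k'}$
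with characteristic forms of positive degree. In case such forms occur, we
replace $\Psi_k$ by the orthogonal complement to them, that is, by the
span of the lowest degree forms found above. This is the meaning of
$\Psi_k$ in the statement and in what follows; the only further property
we use is that its elements transform by $\det^k$.
\end{proof}

Next, we produce automorphisms. Fix a closed subgroup $J \subset O(a)$,
and let $\Xi(V) \to \Gr_a(V)$ be the bundle of orthonormal frames modulo
$J$. Let $\widetilde{Z}$ be a connected component of $\Xi(V)
\times_{\Gr_a(V)} Z$. For a chain $c=(L_0 \subset \dots \subset L_r)$, set
$$
\widetilde{Z}_c=\widetilde{Z} \cap (\Xi(L_0) \times D(L_r)).
$$
This is a union of components of the product. Say that a closed form on
$\Gamma\backslash\widetilde{Z}$ has {\em weight $2k$} if its restriction
to every $\widetilde{Z}_c$ has type $(k,k)$ along the complex manifold
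$D(L_r)$.

\begin{lemma}\label{theta}
There are maps of real commutative DG algebras
$$
\Omega^*(\Gamma\backslash\widetilde{Z}) \longrightarrow A
\longleftarrow A' \longrightarrow B
$$
and an automorphism $\theta$ of $B$ with the following properties. The
first map is bijective on cohomology in degrees $<q$ and injective in
degree $q$, and the other two are quasiisomorphisms. A closed form of
weight $2k$ maps into $A' \subset A$, and $\theta$ multiplies its image in
$B$ by $2^{2k}$.
\end{lemma}

\begin{proof}
Let $\Gamma_c \subset \Gamma$ be the stabilizer of $c$, and set
$A_c=\Omega^*(\widetilde{Z}_c)^{\Gamma_c}$. The products of the $A_c$ over
the orbits of chains of given length form a semi-cosimplicial DG
algebra. Let $A$ be its totalization by means of forms on simplices
\cite{Du}. By \eqref{model} and (a), the restriction map
$\Omega^*(\Gamma\backslash\widetilde{Z}) \to A$ has the required property.

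Let $\Gamma'_c \subset \Gamma_c$ be the normal subgroup which fixes $L_r$
pointwise. It is an arithmetic subgroup in the anisotropic group
$SO(L_r^\perp)$, so that $S=\Gamma'_c\backslash D(L_r)$ is a compact
K\"ahler manifold. Thus $A_c$ consists of $\Gamma_c$-invariant forms on a
union of components of $\Xi(L_0) \times S$. The group acts diagonally, and
on $S$, it acts by holomorphic isometries. Write $d=d_\Xi+d_S$, and let
$d^c_S$ be the twisted differential along $S$. Hodge theory on $S$, with
$\Xi(L_0)$ as a space of parameters, gives a decomposition
$$
A_c=\HH \oplus Q \oplus d_SQ \oplus d^c_SQ \oplus d_Sd^c_SQ.
$$
Here $\HH$ consists of forms harmonic along $S$, and $d_Sd^c_S$ is
injective on $Q$. It follows that $A_c/\Ker d^c_S$ and $\Im d^c_S$ are
acyclic for $d_S$, hence also for $d$. Thus both DG algebra maps
$$
A_c \longleftarrow A'_c=\Ker d^c_S \longrightarrow
B_c=\Ker d^c_S/\Im d^c_S
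$$
are quasiisomorphisms, as in \cite{DGMS}. The differential on $B_c$ is
$d_\Xi$. It preserves the degree $s$ of a form along $S$, and we define
$\theta$ as multiplication by $2^s$.

Every face map is the product of a smooth map on the first factor and a
holomorphic map on the second. Therefore it commutes with $d^c_S$ and with
$\theta$, and we can take for $A'$ and $B$ the totalizations of the $A'_c$
and the $B_c$. Finally, a closed form of type $(k,k)$ along $S$ is
separately annihilated by $d_\Xi$, $\partial_S$ and
$\overline{\partial}_S$, for reasons of type. Hence it lies in $A'_c$, and
it has $s=2k$.
\end{proof}

\begin{lemma}\label{weight}
The pullback to $\Gamma\backslash\widetilde{Z}$ of a form $\psi \in
\Psi_k$ has weight $2k$. The invariant Euler form of the plane bundle $P$
has weight $2$. The pullback of a closed $G$-invariant form on $\Xi(V)$
has weight $0$.
\end{lemma}

\begin{proof}
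At a point of $\widetilde{Z}_c$, we have $W_\C=\C\sigma \oplus
\C\overline{\sigma} \oplus N_\C$, where $\sigma$, $\overline{\sigma}$ span
the isotropic lines in $P_\C$. Along $\widetilde{Z}_c$, the plane $N$
moves inside $L_0$ and the plane $P$ moves inside $L_r^\perp$. Therefore
under the projection to $\Gr_p(V)$, holomorphic tangent vectors to
$D(L_r)$, antiholomorphic ones, and tangent vectors to $\Xi(L_0)$ go to
the three summands
$$
\Hom(\C\sigma,W^\perp_\C), \qquad
\Hom(\C\overline{\sigma},W^\perp_\C), \qquad \Hom(N_\C,W^\perp_\C),
$$
respectively. Since $\psi$ transforms by $\det^k$, it vanishes unless
exactly $k$ of its arguments lie in the first summand and exactly $k$ lie
in the second. This proves the first claim. The Euler form of $P$
restricts to an invariant $(1,1)$-form on $D(L_r)$, and the last claim is
obvious.
\end{proof}

\begin{theorem}\label{formal}
Let $F \neq \Q$ be a totally real number field. Let $V$ be a quadratic
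space over $F$ which has signature $(p,q)$, $p,q \geq 3$, at one real
place and is definite at the others, and let $\Gamma \subset SO_0(p,q)$ be
a torsion-free arithmetic subgroup of $SO(V)$.
\begin{enumerate}
\item[(i)] If $p$ is even, the manifold $Y=\Gamma\backslash
SO_0(p,q)/(SO(p) \times SO(q))$ is $(q-2)$-formal.
\item[(ii)] For any $p$, the frame bundle $Y^{fr}=\Gamma\backslash
SO_0(p,q)/SO(q)$ is $(q-3)$-formal.
\end{enumerate}
\end{theorem}

\begin{proof}
For (i), let $p=2m$, and take $J=SO(2)^{m-1}$. Then $\widetilde{Y}=
\Gamma\backslash\widetilde{Z}$ is the bundle over $Y$ of decompositions
$W=P_1 \oplus \dots \oplus P_m$ into oriented planes, with fiber
$SO(p)/SO(2)^m$. Let $\lambda_j$ be the Euler class of $P_j$. By
Lemma~\ref{vz} and the Leray--Hirsch theorem, the cohomology of
$\widetilde{Y}$ in degrees $<q$ is spanned by the classes
\begin{equation}\label{monomial}
\psi\,\lambda_1^{n_1}\cdots\lambda_m^{n_m}, \qquad \psi \in \Psi_k.
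\end{equation}
In particular, $H^1(\widetilde{Y},\Q)=0$. Let $M$ be a $(q-1)$-minimal
model of $\widetilde{Y}$.

Fix $j$, and let $P_j$ play the role of $P$. By Lemma~\ref{theta}, $M
\otimes \R$ is also a $(q-1)$-minimal model of the corresponding algebra
$B$, so that $\theta$ lifts to an automorphism $\varphi_j$ of $M \otimes
\R$. By Lemma~\ref{weight}, $\varphi_j$ multiplies the class
\eqref{monomial} by $2^{2k+2n_j}$. Hence the composition
$\varphi_1\cdots\varphi_m$ multiplies it by $2^w$, where
$$
w=2mk+2n_1+\dots+2n_m.
$$
Since $\psi$ has degree $pk=2mk$, this is exactly the degree of the
class. Thus Lemma~\ref{sullivan} applies, with $n=q-1$. We take for
$\Sigma$ the Weyl group of $SO(p)$. It acts freely on $\widetilde{Y}$, and
$\widetilde{Y}/\Sigma \to Y$ is an isomorphism on rational
cohomology. This proves (i).

For (ii), take $J$ trivial. Then $Y^{fr}$ is the circle bundle over
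$\Gamma\backslash\widetilde{Z}$ associated to $P$. Its de Rham algebra is
quasiisomorphic to $\Omega^*(\Gamma\backslash\widetilde{Z})[\xi]$, where
$\xi$ has degree $1$ and $d\xi$ is the Euler form of $P$. Adjoin $\xi$ to
all the algebras of Lemma~\ref{theta}, and set $\theta(\xi)=4\xi$; by
Lemma~\ref{weight}, all the properties are preserved. On the other hand,
$Y^{fr}$ is a principal $SO(p)$-bundle over $Y$, and by Lemma~\ref{vz},
$H^*(Y,\R)$ is free over $H^*(BSO(p),\R)$ in degrees $<q$. The Koszul
complex of the bundle then shows that $H^*(Y^{fr},\R)$ is spanned by the
$\Psi_k$ in degrees $\leq q-2$. On $\Psi_k$, the automorphism $\theta$
acts by $2^{2k}=t^{pk}$, where $t=2^{2/p}$. It remains to apply
Lemma~\ref{sullivan} with $n=q-2$ and $\Sigma$ trivial.
\end{proof}

\end{document}
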